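\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}

\newcommand{\pf}{\noindent {\bf Proof.} }
\newcommand{\eps}{\varepsilon}
\newcommand{\claim}[1]{\medskip\textit{Claim #1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\def\qed{\hfill \rule{4pt}{7pt}\medskip}

\begin{document}

\title{Minimum degree condition for near-perfect matchings in linear $3$-graphs, and conjectures of Aharoni--Berger and K\'ezdy--Snevily}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a linear $3$-partite $3$-graph with $n$ vertices in each class. We prove that if $n$ is large and all degrees are at least $(2/3+\eps)n$, then $H$ has a matching of size $n-1$. Neither $2/3$ nor $n-1$ can be improved, and the case of degree $n$ is Montgomery's theorem on partial transversals of Latin squares. We also prove a non-partite version. The method settles, for large $n$, the Aharoni--Berger conjecture for simple graphs and the even case of the K\'ezdy--Snevily conjecture: any $n$ edge-disjoint matchings of size $n+1$ in a bipartite graph have a rainbow matching of size $n$, and for any $n-1$ permutations of $n$ points, some permutation agrees with each of them at most once.
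\end{abstract}

\section{Introduction}

A {\it $3$-graph} $H$ has a vertex set $V(H)$ and a set of $3$-element subsets of $V(H)$, called edges. It is {\it $3$-partite}, with classes $V_1,V_2,V_3$, if these sets partition $V(H)$ and every edge meets all three. The {\it degree} of a vertex and the {\it co-degree} of a pair count the edges containing them, and $\delta_1(H)$ is the smallest degree. We call $H$ {\it linear} if no co-degree exceeds one. A {\it matching} is a set of disjoint edges; it is {\it perfect} if it misses no vertex. A {\it fractional matching} gives the edges non-negative weights whose sum at each vertex is at most one; it is perfect if all these sums equal one.

Let $H$ be $3$-partite with $n$ vertices in each class, where $n$ is large. Lu, Wang, and Yu \cite{LWY2} showed that if all pairs from different classes have co-degree at least $\lfloor n/2\rfloor$, then only parity can prevent a perfect matching. Co-degree $n/3$ already forces a matching of size $n-1$ \cite{HZZ,LWY1}. At the other extreme, if all these co-degrees equal one, then $H$ is a Latin square and its matchings are partial transversals. Parity again rules out a perfect matching for the cyclic group of even order. The Ryser--Brualdi--Stein conjecture predicts a matching of size $n-1$, and of size $n$ when $n$ is odd. After the bounds $n-\sqrt n$ \cite{BVW,Wo}, $n-O(\log^2n)$ \cite{HS} and $n-O(\log n/\log\log n)$ \cite{KPSY}, Montgomery \cite{Mo23} reached $n-1$ for large $n$. He also proved Brouwer's conjecture that Steiner triple systems of order $n$ have matchings of size at least $(n-4)/3$, again for large $n$.

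Montgomery's proof applies to hypergraphs satisfying pseudorandomness conditions. Under a minimum degree condition alone, Im and Lee \cite{IL} showed that a linear $3$-graph on $n$ vertices with $\delta_1\ge (1/3+o(1))n$ has a matching missing $o(n)$ vertices.

Two well-known conjectures strengthen the bound $n-1$ in other directions. Given matchings in a graph, each with its own colour, a matching in their union is {\it rainbow} if its edges have different colours.

\begin{conj}[Aharoni and Berger \cite{AB}]\label{cAB}
Any $n$ matchings of size $n+1$ in a bipartite multigraph have a rainbow matching of size $n$.
\end{conj}

Pokrovskiy proved this with $n+o(n)$ in place of $n+1$, first for edge-disjoint matchings \cite{P17} and then in general \cite{P18}. Munh\'a Correia, Pokrovskiy, and Sudakov \cite{CPS} reduced the error term to $O(n^c)$ with $c<1$.

Let $f(n,2)$ be the least size of a set of permutations of $[n]=\{1,\dots,n\}$ such that every permutation of $[n]$ agrees with some member of the set in at least two places.

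\begin{conj}[K\'ezdy and Snevily; see \cite{CW}]\label{cKS}
If $n$ is even then $f(n,2)=n$, and if $n$ is odd then $f(n,2)>n$.
\end{conj}

The rows of a Latin square without a transversal show that $f(n,2)\le n$ for even $n$. The best lower bound we know of is $f(n,2)>3n/4$, due to Hendrey and Wanless \cite{HW}.

The following example limits what a degree condition can achieve. Take a Latin square of order $n$ with a subsquare of order $s\le n/2$, and delete the edges of the subsquare. The minimum degree becomes $n-s$. Each remaining edge has at least two vertices outside the subsquare, so no matching has more than $3(n-s)/2$ edges. Likewise, deleting a subsystem of order $s$ from a Steiner triple system of order $n$ leaves minimum degree $(n-s)/2$ and no matching with more than $(n-s)/2$ edges. Thus the constants $2/3$ and $1/3$ in our first theorem are best possible.

\begin{theorem}\label{dirac}
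Let $\eps>0$, let $n$ be sufficiently large, and let $H$ be a linear $3$-graph.
\begin{itemize}
\item[$(i)$] If $H$ is $3$-partite with $n$ vertices in each class and $\delta_1(H)\ge(2/3+\eps)n$, then $H$ has a matching of size $n-1$.
\item[$(ii)$] If $H$ has $n$ vertices and $\delta_1(H)\ge(1/3+\eps)n$, then $H$ has a matching of size $\lfloor n/3\rfloor-1$.
\end{itemize}
\end{theorem}

The matching sizes are also best possible (see \cite{BH} for $(ii)$). Theorem~\ref{dirac} contains both results of Montgomery quoted above, and its proof does not use them. Our other two theorems concern the conjectures.

\begin{theorem}\label{tAB}
For $n$ sufficiently large, any $n$ edge-disjoint matchings of size $n+1$ in a simple bipartite graph have a rainbow matching of size $n$.
\end{theorem}

\begin{theorem}\label{tKS}
For $n$ sufficiently large, $f(n,2)\ge n$. In particular, $f(n,2)=n$ if $n$ is also even.
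\end{theorem}

{\bf Remark}. We do not prove Conjecture~\ref{cAB} for multigraphs, or the strict inequality in Conjecture~\ref{cKS}. The latter would imply Ryser's conjecture.

\medskip

In Section 2 we treat hypergraphs that are close to a Latin square, in the weak sense of having degrees above $2n/3$. We use the absorbing method of R\"odl, Ruci\'nski, and Szemer\'edi \cite{RRS}. The plan of adding up the uncovered vertices with the help of a flexible supply of pairs is due to Montgomery \cite{Mo23}. The main new tool is Lemma~\ref{good}: after few edges are discarded, every set that is a short signed sum of edges has an absorber. Its proof uses entropy increments of a random walk, in the spirit of \cite{KV}. Section 3 deals with hypergraphs far from a Latin square, and the theorems are deduced in Section 4.

\section{Hypergraphs close to a Latin square}

To handle both parts of Theorem~\ref{dirac} together, we attach to a linear $3$-graph $H$ a linear $3$-partite $3$-graph $\tilde H$ with classes $V_1,V_2,V_3$. In the {\it partite case}, $H$ is $3$-partite and $\tilde H=H$. In the {\it general case}, the $V_i$ are labelled copies of $V(H)$, and each edge of $H$ gives six edges of $\tilde H$, one for each labelling; this doubles the degrees. The words {\it distinct}, {\it disjoint}, {\it coincide} and {\it matching} always refer to the underlying vertices of $H$. A subgraph of $\tilde H$ is {\it $(n,\eps)$-dense} if its classes have size at most $n$ and its degrees are at least $(2/3+\eps)n$. The goal of this section is the following.

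\begin{lemma}\label{core}
Let $\eps>0$, let $n$ be sufficiently large, and suppose $\tilde H$ is $(n,\eps)$-dense.
\begin{itemize}
\item[$(i)$] If $|V_1|=|V_2|=|V_3|$, then $H$ has a matching missing at most three vertices in the partite case, and at most five in the general case.
\item[$(ii)$] In the partite case, if $(|V_1|,|V_2|,|V_3|)$ is $(N+1,N+1,N)$ or $(N,N,N+3)$, then $H$ has a matching of size $N$.
\end{itemize}
\end{lemma}

Throughout the section $n$ is large and implicit constants may depend on $\eps$. We begin with almost perfect matchings. Molloy and Reed \cite{MR} proved that the edges of a linear $3$-graph of maximum degree at most $\Delta$ can be partitioned into $\Delta+O(\Delta^{2/3}\log^4\Delta)$ matchings.

\begin{lemma}\label{nibble}
Fix $C>0$. If a linear $3$-graph on at most $n^3$ vertices has a fractional matching $w$ of total weight $s\ge n/C$ with all weights at most $C/n$, then it has a matching of size at least $(1-n^{-1/4})s$.
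\end{lemma}

\pf Keep each edge $e$ independently with probability $nw(e)/C$. By Chernoff's bound, with high probability at least $(1-n^{-1/3})ns/C$ edges are kept and the maximum degree is at most $(1+n^{-1/3})n/C$. Take the largest matching in the partition of Molloy and Reed. \qed

The next lemma is a quantitative form of the result of \cite{IL}.

\begin{lemma}\label{almost}
If $\tilde H$ is $(n,\eps)$-dense and its classes have equal size, then $H$ has a matching missing $O(n^{3/4})$ vertices.
\end{lemma}

\pf A linear $3$-partite $3$-graph with classes of size $N$ and degrees at least $2N/3$ has a perfect fractional matching. Otherwise Farkas' lemma gives vertex weights $g$, which we may shift to have minimum $0$ on each class, and a number $\theta$ such that every edge has weight at least $\theta$ and $g(V_1)+g(V_2)+g(V_3)<\theta N$. The edges at a vertex of weight $0$ show that $g(V_i)+g(V_j)\ge2\theta N/3$ for all $i\ne j$, a contradiction.

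Take $t=\lfloor\eps n\rfloor$ perfect fractional matchings of $\tilde H$ in turn, deleting each edge once its accumulated weight reaches $1$. A vertex loses at most $t$ edges, so this is possible. Their average has weights at most $2/t$. It gives a perfect fractional matching of $H$ with weights $O(1/n)$, and Lemma~\ref{nibble} applies. \qed

We now turn to absorbers. Write $u\sim v$ if $u$ and $v$ lie in a common edge. Deleting $v$ from an edge through $v$ leaves a {\it link pair} of $v$. In an $(n,\eps)$-dense hypergraph a vertex has at most $(1/3-\eps)n$ non-neighbours in each other class. So, for any vertices $a,u,v$,
\begin{equation}\label{three}
\text{at least $3\eps n$ edges $att'$ satisfy $t\sim u$ and $t'\sim v$,}
\end{equation}
where $t,t'$ have prescribed classes, different from those of $u,v$ respectively.

We identify sets of vertices of $\tilde H$ with their indicator vectors. A {\it move} from the pair $(u,v)$ via $a$ consists of a {\it middle} edge $att'$ and two {\it outer} edges $utu'$ and $vt'v'$. It leads to $(u',v')$, and $u+v+u'+v'-a$ is a signed sum of its three edges. Given $u,v,a$, each of $t,t',u',v'$ determines the move. The reverse of a move is again a move.

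A {\it state} is a pair in $V_1\times V_2$. From a state, the class of $a$ determines the classes of $t$ and $t'$, and by (\ref{three}) there are $\Theta(n)$ moves via $a$. If $a,a'$ lie in the same class, a {\it double move} is a move from a state $(u,v)$ via $a$, followed by a move via $a'$ using the same classes for $t,t'$. It leads to a state $(u'',v'')$, and
\begin{equation}\label{double}
u''+v''-(u+v-a+a')\quad\text{is a signed sum of six edges.}
\end{equation}

An {\it absorber} for a set $S$ is a set $W$ disjoint from $S$ such that both $W$ and $W\cup S$ have perfect matchings in $H$. A {\it star} is an edge of $\tilde H$, its {\it centre}, together with a link pair of each vertex of the centre. These pairs form the {\it rim}. There are $\Theta(n^5)$ stars. A star is {\it $C$-good} if its nine vertices are distinct and, for every set $U$ with $|U|\le2n/\log^2n$, its rim has an absorber of size at most $C\log n$ disjoint from $U$.

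\begin{lemma}\label{stars}
For all $\eps,\gamma>0$ there is $C$ such that if $\tilde H$ is $(n,\eps)$-dense, then all but $\gamma n^5$ stars are $C$-good.
\end{lemma}

\pf A {\it step} consists of a star, two further edges, and six consecutive double moves. The vertices $a'$ of the double moves are those of the rim, and the vertices $a$ are those of the two edges, in some fixed order that respects classes. A step joins its first state to its last state. Given the star, the two edges and either of these states, there are $\Theta(n^{12})$ steps. So the steps form a multigraph on the states with all degrees $\Theta(n^{21})$.

Let $X_0,X_1,\dots$ be the stationary random walk on this multigraph. It is reversible, and it may traverse a step in either direction. We regard a walk as including its steps, and call the places occupied by vertices its {\it positions}. Consecutive steps share the two positions of their common state.

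Given its starting state and direction, generate a step by choosing the star, the two edges and the moves, in that order. By the counts above, each choice is uniform up to a constant factor, conditional on the earlier ones. Hence
\begin{equation}\label{spread}
\begin{gathered}
\text{a position takes any given value with probability $O(1/n)$,}\\
\text{conditional on all choices before the one that fills it.}
\end{gathered}
\end{equation}
Each star is the star of the first step with probability $\Theta(n^{-5})$. Conditional on this star, $X_0$ takes each value with probability $O(n^{-2})$.

\claim{1} Any two positions coincide with probability $O(1/n)$.

This follows from (\ref{spread}) for positions filled by different choices, and it is clear within a star or an edge. Within a move, linearity shows that $u'=t'$ forces $u=a$ and that $v'=t$ forces $v=a$; these cases have been dealt with. Finally, generating a step outwards from any pair $(u',v')$ in it shows that this pair takes each value with probability $O(n^{-2})$. The same holds for $X_0$. $\Box$

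\medskip

Fix a small $\beta>0$. Let $h(s)\le2\log n$ be the conditional entropy of $X_s$ given $X_0$. If $\Gamma_{[s]}$ denotes the first $s$ steps, then stationarity and the Markov property give, for the mutual information,
\begin{equation}\label{info}
I(\Gamma_{[s]};X_\ell\mid X_0)=h(\ell)-h(\ell-s)\qquad(0\le s\le\ell).
\end{equation}
In particular $h$ is non-decreasing. So $h(4\tau)-h(\tau)\le\beta\log n$ for some $\tau=4^j\lceil\log n\rceil$ with $0\le j\le2/\beta$. Choose $\ell\in(2\tau,4\tau]$ with $h(\ell)-h(\ell-1)\le\beta$. Let $\Gamma$ be the walk of length $\ell$, and let $\Gamma'$ be a copy of $\Gamma$ that is conditionally independent of it given $(X_0,X_\ell)$. The two walks share the four positions of their end states.

\claim{2} With probability at least $1-2\beta-o(1)$, no two positions of $\Gamma\cup\Gamma'$ coincide.

Claim 1 deals with two positions of the same walk. Let $s=\lceil\ell/2\rceil$, and let $E$ be the event that a position of $\Gamma'_{[s]}$ outside $X_0$ coincides with a position of $\Gamma$. Let $P$ be the law of $(\Gamma,\Gamma'_{[s]})$, and let $Q$ be the law that makes these conditionally independent given $X_0$. By (\ref{spread}), $Q(E)=O(\ell^2/n)$. By (\ref{info}), the relative entropy satisfies
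$$D(P\|Q)=I(\Gamma'_{[s]};\Gamma\mid X_0)=I(\Gamma'_{[s]};X_\ell\mid X_0)\le\beta\log n.$$
The standard inequality $P(E)\log(1/Q(E))\le D(P\|Q)+\log2$ gives $P(E)\le\beta+o(1)$. By reversibility, the same bound holds for the other half of $\Gamma'$. $\Box$

\claim{3} If no two positions coincide, then the vertices of $\Gamma\cup\Gamma'$ outside the first star of $\Gamma$ form an absorber for the rim of that star.

In a double move, give the sign $+$ to the outer edges of the first move and the middle edge of the second, and $-$ to the other three edges. Give $+$ to the centre of the star and to the two further edges, and $-$ to the other three edges of the star. Reverse the signs in every step traversed backwards, and then reverse all signs in $\Gamma'$. Now each position lies in exactly one edge of each sign, so we have two matchings on the same vertex set. Delete the four edges of the first star. One matching then covers the stated set, and the other covers this set and the rim. $\Box$

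\medskip

Choose $C$ so that $\Gamma\cup\Gamma'$ has at most $C\log n$ positions. Let $\sigma$ be the first star of $\Gamma$. If $\sigma$ has distinct vertices but is not $C$-good, let $U_\sigma$ be a set witnessing this, depending only on $\sigma$; otherwise let $U_\sigma=\emptyset$. By (\ref{spread}), the positions of $\Gamma$ outside $\sigma$ meet $U_\sigma$ with probability $O(\ell/\log^2n)=o(1)$. The same would hold for $\Gamma'$ if it were conditionally independent of $\Gamma_{[1]}$ given $X_0$. But $I(\Gamma_{[1]};\Gamma'\mid X_0)\le\beta$ by (\ref{info}). So, by Pinsker's inequality, $\Gamma'$ meets $U_\sigma$ with probability at most $\sqrt\beta+o(1)$.

By Claims 2 and 3, $\sigma$ fails to be $C$-good with probability at most $2\beta+\sqrt\beta+o(1)$. Thus $O(\sqrt\beta\,n^5)$ stars are not $C$-good, where the implicit constant is independent of $\beta$. \qed

\begin{lemma}\label{good}
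Let $\tilde H$ be $(n,\eps)$-dense. There are a set $X\subseteq V(H)$ with $|X|\le\eps n/100$ and an $(n,\eps/2)$-dense spanning subgraph $G$ of $\tilde H-X$ with the following property. If a set $S$ of distinct vertices is a signed sum of at most $200$ edges of $G$, and $|U|\le n/\log^2n$, then $S$ has an absorber of size $O(\log n)$ disjoint from $U$.
\end{lemma}

\pf Apply Lemma~\ref{stars} with $\gamma$ small in terms of $\eps$. Call an edge {\it fine} if at most a fraction $1/400$ of the stars with that centre are not $C$-good. Only $O(\gamma n^2)$ edges are not fine. Let $X$ consist of the vertices having a copy in more than $\eps n/4$ such edges, and let $G$ consist of the fine edges of $\tilde H-X$. The size and density conditions follow.

Write $S=\sum_{e\in E^+}e-\sum_{e\in E^-}e$. Pair up the positive and negative occurrences of each vertex in this sum, leaving one positive occurrence of each $v\in S$ unpaired. For each pair of occurrences and each unpaired occurrence, choose independently a uniformly random link pair of the vertex in $\tilde H$. Each edge $e$ of the sum then receives a uniformly random star, with rim $S_e$ say. With probability at least $1/2-o(1)$, all these stars are $C$-good and the link pairs are disjoint from each other and from $U\cup S$. Fix such an outcome. Choose absorbers $W_e$ for the $S_e$ in turn, avoiding $U\cup S$ and everything chosen before.

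Let $W$ be the union of the link pairs and the $W_e$. It is partitioned by the sets $S_e\cup W_e$ $(e\in E^+)$ and $W_e$ $(e\in E^-)$. The set $W\cup S$ is partitioned by the sets $W_e$ $(e\in E^+)$, the sets $S_e\cup W_e$ $(e\in E^-)$, and the edges formed by each $v\in S$ with the link pair of its unpaired occurrence. So $W$ is an absorber for $S$. \qed

The last tool is a version of Montgomery's robustly matchable graphs \cite{Mo19}.

\begin{lemma}\label{template}
For $N$ large and $0\le m\le N$, there is a bipartite graph with $O(N\log^2N)$ edges and sides $I$ and $F\cup F'$, where $|I|=2N-m$ and $|F|=|F'|=N$, that has a perfect matching after any $m$ vertices of $F$ are deleted.
\end{lemma}

\pf Include each edge with probability $\log^2N/N$. By a union bound, the following hold with high probability. For $s\le N/2$, any $s$ vertices of $I$ have at least $s$ neighbours in $F'$, and any $s$ vertices of $F\cup F'$ have at least $s$ neighbours in $I$. Any two sets of size at least $N/2$ on opposite sides are joined by an edge. So, after the deletion, two sets on opposite sides with no edge between them have total size at most $|I|$. Hall's theorem applies. \qed

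\noindent{\bf Proof of Lemma~\ref{core}.} Take $X$ and $G$ from Lemma~\ref{good}. Until the end of Claim 4, edges, link pairs and classes are those of $G$. Let $\|\omega\|$ be the least number of edges in a signed sum equal to the vector $\omega$. The {\it profile} of $\omega$ is the triple of its sums over the three classes.

\claim{1} Let $\omega$ be an integer vector of $\ell_1$-norm at most $10$ whose profile is, modulo $(1,1,1)$, that of a pair in $V_i\times V_j$. (We allow $i=j$.) Then there are $\Omega(n)$ pairs $(u,v)\in V_i\times V_j$ with $\|\omega-u-v\|\le100$, no two having the same $u$ or the same $v$.

Suppose first that $(i,j)=(1,2)$; we allow norm $11$ here. Take any state $(u_0,v_0)$. After subtracting a multiple of an edge, with coefficient at most $4$ in absolute value, $\omega-u_0-v_0$ is a sum of at most $12$ differences $a'-a$ within classes. Make the corresponding double moves, followed by one with $a=a'$. The last move has $\Omega(n)$ outcomes, and by (\ref{double}) each gives $\|\omega-u-v\|\le82$. If $i=j=3$, apply this to $a-\omega$ for some $a\in V_3$, and then make one move via $a$. The other cases are symmetric. $\Box$

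\medskip

An {\it input} is a sequence $(s_1,\dots,s_r)$ of vertices of prescribed classes. A {\it chain} for it is a sequence of distinct vertices $u_1,t_1,\dots,u_{r+1},t_{r+1}$ of prescribed classes such that
$$t_is_iu_{i+1}\quad(i\le r)\qquad\text{and}\qquad u_it_io_i\quad(i\le r+1)$$
are edges, for some vertices $o_i$. The chain {\it belongs to} $\mathbf o=(o_1,\dots,o_{r+1})$, and its {\it ends} are $u_1$ and $t_{r+1}$. The edges $t_is_iu_{i+1}$ cover the input and the whole chain except its ends. Summing the edges with signs gives
\begin{equation}\label{chain}
\Big\|\sum o_i+u_1+t_{r+1}-\sum s_i\Big\|\le2r+1.
\end{equation}
Given the input and $\mathbf o$, any one term determines the chain, so at most $n$ chains belong to $\mathbf o$. Choosing the edges $t_is_iu_{i+1}$ in order and using (\ref{three}), we see that there are $\Omega(n^r)$ chains with any given distinct ends.

In the {\it cyclic pattern} of classes, $u_i,s_i\in V_i$, $o_i\in V_{i+1}$ and $t_i\in V_{i+2}$, with indices of classes modulo $3$. A {\it system} is a tuple $\mathbf o$ together with {\it companions}, which are sets $B$ with $\|B-\sum o_i\|\le151$. We use four random procedures to generate systems; each produces nothing if a required vertex does not exist.

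\begin{itemize}
\item[(A)] Use the cyclic pattern with $r=9$, and choose $\mathbf o$ uniformly. By Claim 1, fix $u\in V_1$ and $v\in V_3$ with $\|u+v+\sum o_i\|\le100$. The companions are the disjoint unions of a link pair of $u$ and a link pair of $v$.
\item[(B)] Use the cyclic pattern with $r=6$, and choose $\mathbf o$ uniformly. Pick $z\in V_2$ with $\|z-\sum o_i\|\le150$, outside a given set $U$ of size $o(n)$. The companion is $\{z\}$.
\item[(B$'$)] As in (B), but with $z\in V_3$, $r=9$, and the following classes:
$$s:\ 1,1,2,2,3,3,3,3,3;\qquad u:\ 3,3,3,3,3,1,1,1,1,1;\qquad t:\ 2,2,1,1,2,2,2,2,2,3.$$
\item[(C)] (Partite case only.) Use the cyclic pattern with $r=8$, and choose $(o_2,\dots,o_8)$ uniformly. Pick $a\in V_3$ with $\|a-o_2-\dots-o_8\|\le150$, and then a uniformly random edge $ao_1o_9$. The companion is empty.
\end{itemize}
In the four cases, the profile of the input, and that of the ends together with a companion, are
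\begin{equation}\label{profiles}
(3,3,3)\to(2,2,2),\quad(2,2,2)\to(1,1,1),\quad(2,2,5)\to(0,0,3),\quad(3,3,2)\to(1,1,0).
\end{equation}

\claim{2} For each procedure and each input, with probability $\Omega(1)$ we obtain a system to which $\Omega(n)$ chains for that input belong.

Since at most $n$ chains belong to a system, it suffices to show that the expected number is $\Omega(n)$. For (A) this holds because there are $\Omega(n^{r+2})$ chains and at most $n^{r+1}$ tuples.

For (B) and (B$'$), apply Claim 1 to $\sum s_i-u_1$ for each $u_1$. This gives $\Omega(n^2)$ pairs of distinct ends for which some $z\notin U$ has $\|\sum s_i-u_1-t_{r+1}-z\|\le100$. By (\ref{chain}), $\Omega(n^{r+2})$ chains belong to tuples for which the procedure succeeds.

For (C), fix $u\in V_1$ and $v\in V_2$ with $\|\sum s_i-u-v\|\le100$. There are at least $n/3$ edges $ut_1b$ with $t_1\in V_3$ and $t_1\sim s_1$. For each of them, (\ref{three}) gives $\Omega(n)$ edges $vu_9b'$ with $u_9\in V_3$, $u_9\sim s_8$ and $b'\sim b$. Let $bb'a'$ be the edge through $b$ and $b'$. Choosing $t_is_iu_{i+1}$ for $2\le i\le7$ by (\ref{three}), we get $\Omega(n^8)$ partial chains $t_1,u_2,\dots,t_8,u_9$. For each of them, $o_2+\dots+o_8$ differs from $\sum s_i+t_1+u_9$ by $15$ edges, and the latter differs from $a'$ by at most $103$ edges. So the procedure succeeds on the tuple $(o_2,\dots,o_8)$. Whichever $a$ it picks, (\ref{three}) gives $\Omega(n)$ edges $ao_1o_9$ with $o_1\sim t_1$ and $o_9\sim u_9$. All but $O(1)$ of these complete the chain, as its ends lie in different classes. There are at most $n^7$ tuples $(o_2,\dots,o_8)$, so the claim follows. $\Box$

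\medskip

The {\it final type} is (B) in case $(i)$, (C) for class sizes $(N+1,N+1,N)$, and (B$'$) for $(N,N,N+3)$. Run procedure (A) and the procedure of the final type $\lceil\log^2n\rceil$ times each, taking $U$ to be the set of vertices $z$ picked so far. There are at most $n^9$ inputs of each type. By Claim 2, we can fix an outcome in which every input has $\Omega(n)$ chains belonging to one system of its type.

\claim{3} For each of these systems and each $i\le r+1$, there is a family of at most $2n/\log^8n$ link pairs of $o_i$, called {\it packets}, with the following properties. All packets are disjoint from each other and from the vertices $z$. For every input, some system of its type has at least $n^{9/10}$ disjoint chains in which each $u_it_i$ is a packet of the $i$th family.

Assign each vertex of $H$ independently to at most one family, with probability $p=\log^{-4}n$ for each. Let a family consist of the link pairs of its $o_i$ that have both vertices assigned to it and avoid the vertices $z$. (A pair occurring with two labellings is taken once.) For a fixed input and system, each vertex lies in $O(1)$ chains. So among $\Omega(n)$ chains we can find $\Omega(n)$ that are disjoint and avoid the vertices $z$. Each consists of packets with probability at least $p^{20}$, independently. Chernoff's bound and a union bound give the claim. $\Box$

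\medskip

The {\it capacity} $m$ of a system is $\lceil n^{4/5}\rceil$ for type (A), and $1$ otherwise. Greedily choose companions $B_1,\dots,B_m$ for each system, disjoint from each other and from all packets.

\claim{4} There is a set $W$ of size $o(n)$, containing all packets and chosen companions, with the following property. Suppose that, for each system, we choose $j$ with $0\le j\le m$ and delete from $W$ the sets $B_1,\dots,B_j$ and any $j$ packets of each of its families. Then the remainder has a perfect matching.

Let $N_0=\lceil3n/\log^8n\rceil$. Consider the family attached to a vertex $o_i$. Extend it to a set $F$ of $N_0$ link pairs of $o_i$, and number $m$ of the new pairs as {\it dummies}. Take a set $F'$ of $N_0$ further link pairs of $o_i$. Take also a set $I$ of $2N_0-m$ four-element sets, each the union of a link pair of $x$ and a link pair of $y$, where $xy$ is some link pair of $o_i$. All of this can be done greedily with new vertices. If $Q\in I$ and $P\in F\cup F'$, then $\|Q+P\|\le4$.

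For each family, place the graph of Lemma~\ref{template} on $I$ and $F\cup F'$, and choose an absorber for $Q\cup P$ for each of its edges $QP$. For each system and each $k\le m$, choose an absorber for the union of $B_k$ and the $k$th dummies of its families. This union is a signed sum of at most $161$ edges. By Lemma~\ref{good} we can keep all these absorbers disjoint from each other and from the earlier sets, since in total we use $O(N_0\log^5n)=O(n/\log^3n)$ vertices. Let $W$ be the union of everything chosen.

After the deletions, cover $B_k$ and the $k$th dummies with their absorber, for every $k>j$. Exactly $m$ members of each $F$ are now gone. A perfect matching from Lemma~\ref{template} tells us which absorbers to use for the remaining members of $I\cup F\cup F'$. Every other absorber has a perfect matching of its own. $\Box$

\medskip

In particular $W$ has a perfect matching. Cover $X\setminus W$ greedily by disjoint edges of $H-W$. The rest of $\tilde H$ is still $(n,\eps/2)$-dense, even after we drop up to three vertices to equalize the classes. By Lemma~\ref{almost} we obtain a matching of $H-W$ that covers $X\setminus W$ and misses a set $S$ of size $O(n^{3/4})$. In the general case, discard at most two vertices of $S$ and label the others equally. Giving up two edges if necessary, we may assume that $S$ has profile $(t,t,t)$, $(t+1,t+1,t)$ or $(t,t,t+3)$ with $t\ge2$, according to the final type.

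Call the vertices of $S$ {\it loose}. Given an input of loose vertices, Claim 3 provides a system and a chain made of unused packets, as only $O(n^{3/4})$ packets will ever be used. Delete these packets and the next companion of the system from $W$, and add the edges $t_is_iu_{i+1}$ to the matching. Among the loose vertices, the input is replaced by the two ends and the companion. Do this $t-2$ times with type (A) and then once with the final type. By (\ref{profiles}), the loose vertices now have profile $(1,1,1)$, $(1,1,0)$ or $(0,0,3)$, respectively. Claim 4 covers what remains of $W$. \qed

\section{Hypergraphs not close to a Latin square}

It is convenient here to use arrays. In an {\it array} of order $n$, each of the $n^2$ cells is either forbidden or holds a set of symbols, and no symbol appears in two cells of a line (a row or a column). An allowed cell is {\it empty}, {\it single} or {\it multiple} if it holds zero, one, or more symbols. A {\it partial transversal} is a set of allowed cells sharing no line and no symbol. It is a {\it transversal} if it has $n$ cells.

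We first need a lemma on digraphs, similar to the connectivity lemma of Pokrovskiy \cite{P17}.

\begin{lemma}\label{digraph}
For every $0<\alpha<1$ there is $L$ such that the following holds. Let $D$ be a digraph on at most $n$ vertices with minimum out-degree $d\ge2\alpha n$, and let $x$ be a vertex. Then there is a set $S$ with $|S|\ge d-\alpha n$ such that, for all $v\in S\cup\{x\}$ and $w\in S$, there are at least $n^{t-1}/L$ walks from $v$ to $w$ of some length $t\le L$.
\end{lemma}

\pf Let $\theta=\alpha^2/100$. For a vertex $v$, let $R_0$ be its out-neighbourhood, and obtain $R_{j+1}$ from $R_j$ by adding all vertices with at least $\theta^2n$ in-neighbours in $R_j$. Some $j\le\theta^{-2}$ has $|R_{j+1}\setminus R_j|\le\theta^2n$, and then at most $2\theta^2n^2$ arcs leave $R_j$. Delete from $R_j$ the vertices sending out more than $\theta n$ of these arcs, and call the result $R(v)$. Restricting the digraph to $R(v)$ lowers the minimum out-degree by at most $3\theta n$. Each vertex of $R(v)$ is reached from $v$ by $\Omega(n^{t-1})$ walks of some bounded length $t$.

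Start with $A=R(x)$. As long as some $v\in A$ has $|R(v)|\le|A|-\alpha n/8$, where $R(v)$ is computed in $D[A]$, replace $A$ by $R(v)$. This happens at most $8/\alpha$ times, so at the end $|A|\ge d-\alpha n/2$. Let $S$ consist of those $w\in A$ that lie in $R(v')$ for at least half of the $v'\in A$. Then $|A\setminus S|\le\alpha n/4$. For $v\in A$ and $w\in S$, at least $\alpha n/4$ vertices $v'\in R(v)$ have $w\in R(v')$. Concatenating walks proves the lemma. \qed

The next lemma completes a partial transversal when there are symbols to spare. For Latin arrays, a result of this kind was proved by Montgomery, Pokrovskiy, and Sudakov \cite{MPS}.

\begin{lemma}\label{complete}
For every $\beta>0$ there is $\eta>0$ such that the following holds for large $n$. Consider an array of order $n$ in which each line has at most $\eta n$ forbidden cells and at most $n$ symbols. Let $M$ be a partial transversal with at least $(1-\eta)n$ cells, none of them multiple. If every line has at least $\beta n$ allowed cells holding no symbol of $M$, then the array has a transversal.
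\end{lemma}

\pf Let $\alpha=\beta/20$ and $K=\lceil1/\alpha\rceil$, and assume $\eta\le\alpha/8$. Forbid also the cells with more than $K$ symbols; there are at most $\alpha n$ in each line. Let $M'$ be a partial transversal with $|M|\le|M'|<n$ that differs from $M$ in at most $\alpha n/(4K)$ cells. We show that $M'$ can be enlarged by changing a number of cells bounded in terms of $\beta$. For $\eta$ small enough, repeating this proves the lemma.

Let $I=M'\cup\{0\}$, where $0$ stands for a row and a column missed by $M'$. For $F\subseteq M'$, define a digraph $D_F$ on $I$. For $i\ne j$, it has the arc $ij$ if the cell in the row of $i$ and the column of $j$ is allowed and shares no symbol with $M'\setminus F$. We identify the arc with this cell. The cells of $M'\setminus F$ hold at most $n-|F|+\alpha n/4$ symbols. Together with the hypothesis on $M$, this shows that
\begin{equation}\label{deg}
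\text{all in-degrees and out-degrees of $D_F$ are at least $\max\{\beta n,|F|\}-2\alpha n$.}
\end{equation}
Take $L$ from Lemma~\ref{digraph}, and let $L'$ be large in terms of $L$ and $\alpha$. Call $i$ {\it recurrent} in $D_F$ if it starts at least $n^{t-1}/L'$ closed walks of some length $t$ with $3\le t\le L'$. Let $F_0=\emptyset$, and obtain $F_{\ell+1}$ from $F_\ell$ by adding the cells of $M'$ that are recurrent in $D_{F_\ell}$. We only consider $\ell\le1/\alpha$.

\claim{1} For some $\ell$, the vertex $0$ is recurrent in $D_{F_\ell}$.

Choose $\ell$ with $|F_{\ell+1}|\le|F_\ell|+\alpha n$, and put $g=\max\{\beta n,|F_\ell|\}$. Apply Lemma~\ref{digraph} with $x=0$ to $D_{F_\ell}$ and to its reverse. By (\ref{deg}) we get sets $S^+$ and $S^-$ of size at least $g-3\alpha n$. Every member of $S^\pm$ is recurrent, as we see by concatenating walks through two other members. So both sets lie in $F_{\ell+1}\cup\{0\}$, and $|S^+\cap S^-|\ge g-7\alpha n-1\ge\alpha n$. Now concatenate walks from $0$ to $v$, from $v$ to $w$ and from $w$ to $0$, for $v,w\in S^+\cap S^-$. $\Box$

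\claim{2} Let $i$ be recurrent in $D_F$, and let $U$ be a set of $o(n)$ symbols and vertices other than $i$. Then $D_F$ has a cycle through $i$, of length at most $L'$, that avoids $U$ and whose arcs share no symbol.

Consider the closed walks of length $t$ from $i$; they have $t-1$ free vertices. A symbol on an arc and one end of that arc determine the other end. So $o(n^{t-1})$ walks repeat a vertex or use an element of $U$. As $t\ge3$, one of any two arcs of the walk has a free end that is not on the other arc. If the arcs share a symbol, this end has at most $K$ possible values once the other vertices are given. This excludes only $O(n^{t-2})$ more walks. $\Box$

\claim{3} Let $e\in F_\ell$, and let $U$ be a set of at most $n^{1/(\ell+1)}$ symbols and cells of $M'\setminus\{e\}$. Then a set $J\subseteq M'\setminus U$ of bounded size, containing $e$, can be replaced by cells on the same lines so that we again have a partial transversal, and the new cells hold no symbol of $U$ or of $e$.

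We use induction on $\ell$, and may assume that $e$ is recurrent in $D_{F_{\ell-1}}$. Take a cycle through $e$ from Claim 2 that avoids $0$, the set $U$, and the symbols of $e$ and of the cells in $U$. Replace its vertices by its arcs. The cells of $M'$ off the cycle that share a symbol with one of its arcs are bounded in number, and lie in $F_{\ell-1}\setminus U$. Remove them one at a time by the induction hypothesis. Each time, avoid $U$, the symbols of $e$, the other cells awaiting removal, and all cells removed and symbols inserted so far. This adds only $O(1)$ elements to $U$. The resulting replacements are compatible. $\Box$

\medskip

Finally, apply the construction in the proof of Claim 3 to a cycle through $0$, which exists by Claims 1 and 2. This enlarges $M'$ by one cell with boundedly many changes. \qed

To use Lemma~\ref{complete} for permutations, we need a suitable starting point. The proof below follows the augmentation idea of \cite{BVW,Wo}.

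\begin{lemma}\label{start}
Consider an array of order $n$ without forbidden cells, in which each line has at least as many empty cells as multiple cells. Let $\nu$ be the largest size of a partial transversal of empty cells. Then some partial transversal with $n-o(n)$ cells consists of $\nu$ empty cells together with single cells.
\end{lemma}

\pf Let $M$ be a largest partial transversal of this form, and let $|M|=n-t$. Fix $\theta>0$ and suppose $t>4\theta n$. We declare some lines {\it free}, and give each a {\it support}. Initially the free lines are those missed by $M$, and each is its own support. Two free lines are {\it related} if their supports meet. An {\it ejector} for a cell $e\in M$ that has not yet been released is a cell of one of three kinds:
\begin{itemize}
\item[(R)] an empty cell in a free row and in the column of $e$;
\item[(C)] an empty cell in a free column and in the row of $e$;
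\item[(S)] a single cell holding the symbol of $e$, whose row and column are free and unrelated.
\end{itemize}
{\it Releasing} $e$ with this ejector makes its row, its column, or both, free, respectively. The support of each new free line consists of $e$ and the supports of the free lines of the ejector.

By induction, replacing every cell in the support of a free line by its ejector gives a partial transversal of size $|M|$ that misses this line. For unrelated lines the replacements can be made together. By the definition of $\nu$, kinds (R) and (C) release only empty cells, so the set of symbols in use never changes. Hence, by the choice of $M$, a cell whose row and column are free and unrelated is not empty, and if it is single then its symbol is used by $M$.

We proceed in rounds. In each round take a maximal family of ejectors, for different cells of $M$, no two sharing a free line. If the family has at least $\theta n$ members, release these cells; otherwise stop without releasing them. At most $1/\theta$ rounds are completed. In a round, supports at most double in size, apart from one new cell, and the number of supports containing a given element at most triples. So each free line is related to $O(1)$ others.

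Let $r,c,s$ be the numbers of cells released by ejectors of kinds (R), (C), (S). Take a free row containing no ejector of the last family. By maximality, each of its empty cells lies in a related free column, in the column of a cell released by kind (R), or in the column of a cell targeted by the last family. So it has at most $r+\theta n+O(1)$ empty cells.

There are $t+c+s$ free columns. Ignore those related to our row and those used by the last family. In the others, our row has no empty cell, and each single cell holds the symbol of a cell released by kind (S) or targeted by the last family. So the row has at least $t+c-2\theta n-O(1)$ multiple cells. Thus $r\ge t+c-3\theta n-O(1)$. By symmetry $c\ge t+r-3\theta n-O(1)$. Adding these gives $t\le3\theta n+O(1)$, a contradiction. \qed

\section{Conclusion}

\noindent{\bf Proof of Theorem~\ref{dirac}.} Apply Lemma~\ref{core}$(i)$. In part $(ii)$, $\tilde H$ is $(n,2\eps)$-dense, and a matching missing at most five vertices has at least $\lfloor n/3\rfloor-1$ edges. \qed

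For Theorem~\ref{tAB} we use two classical facts about bipartite graphs with sides $X$ and $Y$. First, any $2t-1$ matchings of size $t$ have a rainbow matching of size $t$ (Drisko \cite{Dr}; see \cite{AB} for this form). Second, the union of two matchings $M_X,M_Y$ contains a matching covering both $V(M_X)\cap X$ and $V(M_Y)\cap Y$ (Mendelsohn and Dulmage \cite{MD}).

\medskip

\noindent{\bf Proof of Theorem~\ref{tAB}.} Suppose there is a sequence of counterexamples with $n\to\infty$. Let $G$ be the union of the matchings, with sides $X$ and $Y$. Its degrees are at most $n$. Let $T^\gamma$ be the set of vertices of degree at least $(1-\gamma)n$. Passing to a subsequence, assume that $|T^\gamma\cap X|/n$ and $|T^\gamma\cap Y|/n$ converge for each rational $\gamma\in(0,1)$. Let $a$ and $b$ be the limits of these values as $\gamma\to0$. We may assume $1\ge a\ge b$.

Letting $\gamma$ tend to $0$ slowly with $n$, we get a set $T$ of vertices of degree $n-o(n)$, with $(a+o(1))n$ vertices in $X$ and $(b+o(1))n$ in $Y$. For fixed $\gamma$, the ratio $|T^\gamma\setminus T|/n$ is eventually as small as we like, provided $\gamma$ is small. Assume that $(e_0+o(1))n^2$ edges avoid $T$. Then $T$ spans $(a+b-1+e_0+o(1))n^2$ edges.

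\medskip\textit{Case 1.} $e_0>0$, or $a<1<a+b$.

There are $C,\kappa>0$ such that, for every small fixed $\gamma$, some $\phi:E(G)\to[0,C]$ satisfies
\begin{equation}\label{phi}
\sum_{e\ni v}\phi(e)\le\frac1{n+1}\sum_{e}\phi(e)-\kappa n\qquad\text{for all }v\in T^\gamma.
\end{equation}
Indeed, if $e_0>0$, take the indicator of the edges avoiding $T^\gamma$. Otherwise, since $G$ is simple, each $v\in T^\gamma$ has $d'(v)\ge(1-a)n/2$ neighbours outside $T^\gamma$. Put $\phi=n/d'(v)$ on the edges from $v$ to these neighbours, and $\phi=0$ elsewhere. The two sums in (\ref{phi}) are then $n$ and $n|T^\gamma|$.

Fix a small $\gamma<\kappa/(2C)$ and put $\eta=\gamma/(2C)$. Let $\phi_c$ be the mean of $\phi$ on colour $c$, and give an edge $e$ of colour $c$ the weight
$$\frac{1+\eta(\phi(e)-\phi_c)}{n+1}\in[0,2/n].$$
Each colour has total weight $1$. A vertex of $T^\gamma$ misses at most $\gamma n$ colours, so by (\ref{phi}) its weight is at most $1-\eta\kappa/2$. Any other vertex has weight at most $(1-\gamma)(1+\gamma/2)$. So all vertex weights are at most $1-\sigma$ for a constant $\sigma>0$.

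Reserve each vertex independently with probability $\sigma/4$. With high probability, each colour has $\Omega(n)$ edges with both ends reserved, and weight at least $1-\sigma$ on the edges with neither end reserved. Rescale the latter so that each colour has weight $1$. Lemma~\ref{nibble}, applied to the linear $3$-graph formed by these edges with their colours, gives a rainbow matching of size $n-o(n)$. Add the missing colours greedily on reserved vertices. This contradicts the choice of $G$.

\medskip\textit{Case 2.} Case 1 does not hold, and $b<1$.

If $a=1$, let $Z=T\cap X$. Otherwise $e_0=0$ and $a+b=1$, and we let $Z=T$. In both cases $|Z|=n+o(n)$ and $Z$ spans $o(n^2)$ edges. After removing $o(n)$ vertices from $Z$, each of its vertices has $o(n)$ neighbours in $Z$. Then all but $o(n)$ colours have $n-o(n)$ edges with exactly one end in $Z$; call the other colours {\it exceptional}. Fix $\beta,\gamma>0$ with $|T^\gamma\setminus Z|\le(1-2\beta)n$.

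If $t=n-|Z|$ is positive, each colour has at least $t$ edges avoiding $Z$, and Drisko's theorem gives a rainbow matching of $t$ such edges. Every colour has at least $n/3$ edges with at most one end in $Z$. Using such edges, extend the matching greedily to include all exceptional colours. There remain $N=n-o(n)$ colours and at least $N$ vertices of $Z$.

Form an array whose rows are these colours and whose columns are $N$ of these vertices. If colour $c$ has an edge $zv$ with $v$ unused and outside $Z$, the cell $(c,z)$ holds the symbol $v$; otherwise it is forbidden. No symbol is repeated in a line, and each line has $o(n)$ forbidden cells. Call a symbol {\it light} if it is not in $T^\gamma$. Each line has at least $\beta n$ light symbols.

Reserve each light symbol with probability $\gamma$. Give weight $1/((1-\gamma)n)$ to the cells with an unreserved light symbol, and $1/n$ to those with a symbol that is not light. Each symbol has weight at most $1$. With high probability, each line has weight $1+o(1)$ and $\Omega(n)$ reserved symbols. After rescaling, Lemma~\ref{nibble} gives a partial transversal with $N-o(n)$ cells and no reserved symbol. By Lemma~\ref{complete} the array has a transversal, which completes the rainbow matching.

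\medskip\textit{Case 3.} $a=b=1$.

All but $o(n^2)$ edges lie inside $T$. So there are $X'\subseteq X$ and $Y'\subseteq Y$ of size $n+o(n)$ such that $G[X'\cup Y']$ has minimum degree $n-o(n)$. All but $o(n)$ colours have $n-o(n)$ edges in this subgraph; call the others exceptional. Let $s=\max\{0,n+1-|X'|\}$ and $t=\max\{0,n+1-|Y'|\}$. Each colour has at least $s$ edges avoiding $X'$ and at least $t$ edges avoiding $Y'$. Drisko's theorem gives rainbow matchings $M_X$ and $M_Y$ of $s$ and $t$ such edges, with no colour in common. By the Mendelsohn--Dulmage theorem, their union contains a rainbow matching covering at least $s$ vertices of $X\setminus X'$ and at least $t$ of $Y\setminus Y'$. Extend it greedily to include all exceptional colours.

If $N=n-o(n)$ colours remain, then at least $N+1$ vertices remain in each of $X'$ and $Y'$. Keep exactly $N+1$ in each. The edges between them of the remaining colours form a linear $3$-partite $3$-graph with minimum degree $n-o(n)$. Lemma~\ref{core}$(ii)$ completes the rainbow matching. \qed

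\noindent{\bf Proof of Theorem~\ref{tKS}.} Given permutations $\pi_1,\dots,\pi_{n-1}$, form the array whose cell $(x,y)$ holds $\{i:\pi_i(x)=y\}$. A transversal of this array is a permutation agreeing with each $\pi_i$ at most once. Suppose there is a sequence of such arrays without transversals, with $n\to\infty$.

The {\it excess} of a non-empty cell is its number of symbols minus one, and the excess of a line is the sum over its non-empty cells. Since a line has $n$ cells and $n-1$ symbols,
\begin{equation}\label{excess}
\text{a line of excess $E$ has exactly $E+1$ empty cells.}
\end{equation}
Let $M_0$ be a largest partial transversal of empty cells, and $\nu=|M_0|$. Suppose $\nu\ge\beta n$ along a subsequence, for some $\beta>0$. The partial transversal from Lemma~\ref{start} uses at most $n-\nu$ symbols, so each line has at least $\beta n$ cells holding none of them. Then Lemma~\ref{complete} gives a transversal. Hence $\nu=o(n)$.

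By K\"onig's theorem, the empty cells are covered by $a$ rows and $b$ columns with $a+b=\nu$. Each of these lines contains a cell of $M_0$, and each cell of $M_0$ lies on exactly one of them. By (\ref{excess}) and symmetry, we may assume $a\ge b\ge1$. Let $Q$ be the square formed by the lines missed by $M_0$. It has no empty cell. By (\ref{excess}), rows outside the cover have excess at most $b-1$, and columns outside it have excess at most $a-1$.

Call a symbol {\it weak} if it appears in fewer than $0.9n$ single cells of $Q$, and {\it very weak} if in fewer than $200\nu$. Every symbol appears at least $n-2\nu$ times in $Q$, and the multiple cells of a row of $Q$ hold at most $2b$ symbols. So there are at most $25b$ weak symbols. Let $h$ be the number of very weak ones. Let $M_1$ be a maximal partial transversal in $Q$ of cells holding exactly two symbols, both very weak. Put $\lambda=h-|M_1|$.

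\claim{1} All but $o(n)$ rows of $Q$ have excess at least $0.57\lambda$.

In all but $O(\nu)$ rows, a given very weak symbol lies in a multiple cell of $Q$ off the lines of $M_1$. So in all but $o(n)$ rows of $Q$, this is true for all but $h/1000$ of the very weak symbols. Let $E$ be the excess of such a row. A multiple cell has excess at least half its size, so $E\ge\frac12(h-h/1000)$. Let $h'=h-2|M_1|$ be the number of very weak symbols not used by $M_1$. By maximality, no cell of $Q$ off the lines of $M_1$ holds two of them and nothing else. Hence $E\ge\frac23(h'-h/1000)$. Therefore $\lambda=(h+h')/2\le\frac74E+h/1000$, and the claim follows as $h\le2\lambda$. $\Box$

\medskip

In particular $\lambda\le2b-2$. Extend $M_1$ greedily by single cells of $Q$ so as to use every symbol that is weak but not very weak. What remains of $Q$ is a square of order $N=n-o(n)$, and the number of symbols that are not weak is
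$$N+\nu-1-\lambda\ \ge\ N+2b-1-\lambda.$$
The single cells of this square holding such symbols form a linear $3$-partite $3$-graph with minimum degree at least $(0.9-o(1))n$. If $\lambda\le2b-4$, keep $N+3$ of these symbols. Lemma~\ref{core}$(ii)$ then completes a transversal.

So $\lambda\ge2b-3$, and at least $N+1$ symbols are available. By Claim 1, all but $o(n)$ rows of $Q$ have excess greater than $b-2$. By (\ref{excess}), these rows have empty cells in all $b$ columns of the cover. Fix one such column $y$. Remove from $M_0$ its cell in column $y$, and add the row of that cell to the remaining square. This row is outside the cover, so all but $o(n)$ of its cells in the square are single. Greedily cover the $o(n)$ remaining rows that have no empty cell in column $y$, using single cells with available symbols.

We are left with $N'=n-o(n)$ columns other than $y$, with $N'+1$ rows, and with at least $N'+1$ symbols. Keep $N'+1$ symbols. By Lemma~\ref{core}$(ii)$, we can cover all $N'$ columns. The one row left over has an empty cell in column $y$, and this completes a transversal. The contradiction shows that $f(n,2)\ge n$ for large $n$. \qed

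\begin{thebibliography}{99}\small

\bibitem{AB} R. Aharoni and E. Berger, Rainbow matchings in $r$-partite $r$-graphs, {\it Electron. J. Combin.} {\bf 16} (2009), R119.

\bibitem{BVW} A. E. Brouwer, A. J. de Vries, and R. M. A. Wieringa, A lower bound for the length of partial transversals in a Latin square, {\it Nieuw Arch. Wisk.} {\bf 26} (1978), 330--332.

\bibitem{BH} D. Bryant and D. Horsley, Steiner triple systems without parallel classes, {\it SIAM J. Discrete Math.} {\bf 29} (2015), 693--696.

\bibitem{CW} P. J. Cameron and I. M. Wanless, Covering radius for sets of permutations, {\it Discrete Math.} {\bf 293} (2005), 91--109.

\bibitem{Dr} A. A. Drisko, Transversals in row-Latin rectangles, {\it J. Combin. Theory Ser. A} {\bf 84} (1998), 181--195.

\bibitem{HZZ} J. Han, C. Zang, and Y. Zhao, Matchings in $k$-partite $k$-uniform hypergraphs, arXiv:1611.00290.

\bibitem{HS} P. Hatami and P. W. Shor, A lower bound for the length of a partial transversal in a Latin square, {\it J. Combin. Theory Ser. A} {\bf 115} (2008), 1103--1113.

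\bibitem{HW} K. Hendrey and I. M. Wanless, Covering radius in the Hamming permutation space, {\it European J. Combin.} {\bf 84} (2020).

\bibitem{IL} S. Im and H. Lee, Dirac's theorem for linear hypergraphs, {\it SIAM J. Discrete Math.} {\bf 39} (2025).

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, Random walks on discrete groups: boundary and entropy, {\it Ann. Probab.} {\bf 11} (1983), 457--490.

\bibitem{KPSY} P. Keevash, A. Pokrovskiy, B. Sudakov, and L. Yepremyan, New bounds for Ryser's conjecture and related problems, {\it Trans. Amer. Math. Soc. Ser. B} {\bf 9} (2022), 288--321.

\bibitem{LWY1} H. Lu, Y. Wang, and X. Yu, Almost perfect matchings in $k$-partite $k$-graphs, arXiv:1608.04838.

\bibitem{LWY2} H. Lu, Y. Wang, and X. Yu, Minimum co-degree condition for perfect matchings in $k$-partite $k$-graphs, arXiv:1711.08185.

\bibitem{MD} N. S. Mendelsohn and A. L. Dulmage, Some generalizations of the problem of distinct representatives, {\it Canad. J. Math.} {\bf 10} (1958), 230--241.

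\bibitem{MR} M. Molloy and B. Reed, Near-optimal list colorings, {\it Random Structures Algorithms} {\bf 17} (2000), 376--402.

\bibitem{Mo19} R. Montgomery, Spanning trees in random graphs, {\it Adv. Math.} {\bf 356} (2019), 106793.

\bibitem{Mo23} R. Montgomery, A proof of the Ryser--Brualdi--Stein conjecture for large even $n$, arXiv:2310.19779.

\bibitem{MPS} R. Montgomery, A. Pokrovskiy, and B. Sudakov, Decompositions into spanning rainbow structures, {\it Proc. Lond. Math. Soc.} {\bf 119} (2019), 899--959.

\bibitem{CPS} D. Munh\'a Correia, A. Pokrovskiy, and B. Sudakov, Short proofs of rainbow matchings results, {\it Int. Math. Res. Not.} (2023).

\bibitem{P17} A. Pokrovskiy, Rainbow matchings and rainbow connectedness, {\it Electron. J. Combin.} {\bf 24} (2017), P1.13.

\bibitem{P18} A. Pokrovskiy, An approximate version of a conjecture of Aharoni and Berger, {\it Adv. Math.} {\bf 333} (2018), 1197--1241.

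\bibitem{RRS} V. R\"odl, A. Ruci\'nski, and E. Szemer\'edi, Perfect matchings in large uniform hypergraphs with large minimum collective degree, {\it J. Combin. Theory Ser. A} {\bf 116} (2009), 613--636.

\bibitem{Wo} D. E. Woolbright, An $n\times n$ Latin square has a transversal with at least $n-\sqrt n$ distinct symbols, {\it J. Combin. Theory Ser. A} {\bf 24} (1978), 235--237.

\end{thebibliography}

\end{document}
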